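\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathtools}
\usepackage{bbm}
\usepackage{stmaryrd}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\br}[1]{\llbracket{#1}\rrbracket}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bl}{{\boldsymbol{\ell}}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbbm{1}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Bin}{Bin}

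\title[Sharp bounds for epsilon-nets]{Sharp bounds for epsilon-nets \\ for lines and hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the worst-case size of a smallest $\eps$-net for lines in the plane is $(1+o(1)) \cdot 1/\eps \cdot \log(1/\eps)$, where the logarithm is natural.
  This sharpens a recent theorem of Hoshen and Samotij, who found the order of magnitude.
  For hyperplanes in $\mathbb{R}^d$ the leading constant is $d-1$, and no range space of VC-dimension $d$ has a larger one, which closes a gap left by Koml\'os, Pach, and Woeginger.
  We also prove that even weak $\eps$-nets for lines may need $\Omega\bigl(1/\eps \cdot \log(1/\eps)/\log\log(1/\eps)\bigr)$ points.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\cH$ be a hypergraph, or \emph{range space}, on a finite nonempty set $V$ and let $\eps > 0$.
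A subset of $V$ is an \emph{$\eps$-net} for $\cH$ if it meets all edges with at least $\eps|V|$ vertices.
The \emph{VC-dimension} of $\cH$ is the largest size of a set $U \subseteq V$ such that each subset of $U$ has the form $E \cap U$ with $E \in \cH$, see~\cite{VC}.
Write $f_d(\eps)$ for the least integer such that every hypergraph of VC-dimension at most $d$ has an $\eps$-net with at most $f_d(\eps)$ elements.
Haussler and Welzl~\cite{HW} proved that $f_d(\eps) = O_d\bigl(1/\eps \cdot \log(1/\eps)\bigr)$, and Koml\'os, Pach, and Woeginger~\cite{KPW} showed that, for fixed $d \ge 2$ and $\eps \to 0$,\footnote{All logarithms are natural, and $\br{n}$ stands for $\{1, \dotsc, n\}$.}
\begin{equation}
  \label{eq:KPW}
  d-2+\frac{2}{d+2} - o(1) \le \frac{f_d(\eps)}{1/\eps \cdot \log(1/\eps)} \le d + o(1).
\end{equation}
Their lower bound comes from a random hypergraph.
Geometric range spaces that need the logarithmic factor were found by Pach and Tardos~\cite{PT}, and Kupavskii, Mustafa, and Pach~\cite{KMP} showed that half-spaces in high dimensions match~\eqref{eq:KPW} up to an absolute constant factor.

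The case of lines in the plane, raised by Matou\v{s}ek, Seidel, and Welzl~\cite{MSW}, took longer.
An \emph{$\eps$-net for lines} of a finite set $P \subseteq \mathbb{R}^2$ is an $\eps$-net for the hypergraph formed by the intersections of $P$ with lines; nets for hyperplanes in $\mathbb{R}^d$ are defined in the same way.
The first superlinear lower bound for lines is due to Alon~\cite{Alon}.
Using hypergraph containers, Balogh and Solymosi~\cite{BSol} raised it to $1/\eps \cdot (\log(1/\eps))^{1/3-o(1)}$, and Balogh and Samotij~\cite{BSam} to $1/\eps \cdot (\log(1/\eps))^{1/2-o(1)}$.
Recently, Hoshen and Samotij~\cite{HS} obtained $c/\eps \cdot \log(1/\eps)$, for a small constant $c > 0$ and a sequence of $\eps$ tending to zero.
We determine the asymptotics.

\begin{theorem}
  \label{thm:lines}
  For every $\delta > 0$ and all sufficiently small $\eps > 0$, there is a finite set $P \subseteq \mathbb{R}^2$ all of whose $\eps$-nets for lines have at least $(1-\delta)/\eps \cdot \log(1/\eps)$ points.
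  On the other hand, every finite planar set has such a net with at most $(1+\delta)/\eps \cdot \log(1/\eps)$ points.
\end{theorem}

Lines have VC-dimension two, for which the lower bound in~\eqref{eq:KPW} is $1/2$, so Theorem~\ref{thm:lines} improves on~\eqref{eq:KPW} as well.
It is the case $d=2$ of the next statement.
Let $h_d(\eps)$ be the least integer such that every finite subset of $\mathbb{R}^d$ has an $\eps$-net for hyperplanes with at most $h_d(\eps)$ points.
Hyperplanes in $\mathbb{R}^d$ have VC-dimension $d$, and hence $h_d(\eps) \le f_d(\eps)$.

\begin{theorem}
  \label{thm:hyperplanes}
  For every fixed $d \ge 2$, as $\eps \to 0$, both $h_d(\eps)$ and $f_d(\eps)$ are equal to
  \[
    \bigl(d-1+o(1)\bigr) \cdot \frac{1}{\eps} \log \frac{1}{\eps}.
  \]
\end{theorem}

Our method also applies to \emph{weak} $\eps$-nets for lines, which must meet the same lines but may use arbitrary points of $\mathbb{R}^2$.
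Alon~\cite{Alon} gave a superlinear lower bound here too, and the best bound that we know of is $\Omega\bigl(1/\eps \cdot (\log\log(1/\eps))^{1/10}\bigr)$, due to Balogh and Solymosi~\cite{BSol}.
(The stronger bounds of~\cite{BMN,BBZ} concern nets that have to meet all heavy convex sets.)
We come within a factor of $O(\log\log(1/\eps))$ of the upper bound.

\begin{theorem}
  \label{thm:weak}
  There is a constant $c > 0$ such that, for all sufficiently small $\eps > 0$, some finite set $P \subseteq \mathbb{R}^2$ has no weak $\eps$-net for lines with fewer than $c/\eps \cdot \log(1/\eps)/\log\log(1/\eps)$ points.
\end{theorem}

We do not know whether the factor $\log\log(1/\eps)$ can be removed.
Also, unlike the construction of~\cite{BSol}, ours does not work if the net may use points at infinity.

As in~\cite{BSol,BSam,HS}, our planar sets are random subsets of a grid.
We use the lopsided grid of Elekes~\cite{Elekes}.
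Given $\eta \in (0,1/20]$ and a large integer $n$, let
\begin{equation}
  \label{eq:grid}
  k \coloneqq \lceil n^\eta \rceil,
  \qquad
  V \coloneqq \{0, \dotsc, k\} \times \br{n},
  \qquad
  B \coloneqq k^3 \lfloor n/k^5 \rfloor,
  \qquad
  A \coloneqq n - kB,
\end{equation}
and let $\cG$ be the family of lines $y = a + bx$ with $a \in \br{A}$ and $b \in \br{B}$.
Thus $A = (1-o(1))n$ and $B = (1-o(1))n/k^2$, and each line of $\cG$ contains $k+1$ points of $V$.
A \emph{transversal} of $\cG$ is a subset of $V$ that meets all of these lines.
There are transversals with only $n$ points, such as the columns of $V$.
Our main theorem says that a random transversal whose distribution is spread out, in a sense close to that of~\cite{FKNP}, needs almost $n \log n$ points.

\begin{theorem}
  \label{thm:main}
  Let $\eta \in (0,1/20]$ and $\kappa \ge 1$, and let $n$ be sufficiently large in terms of $\eta$ and $\kappa$.
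  If $\bS$ is a random transversal of $\cG$ such that
  \[
    \Pr(T \subseteq \bS) \le e^n \cdot \left(\frac{\kappa \log n}{k}\right)^{|T|}
    \qquad
    \text{for every $T \subseteq V$,}
  \]
  then $\Ex|\bS| \ge (1-9\eta) \, n \log n$.
\end{theorem}

The proof in~\cite{HS} works for all almost-regular linear hypergraphs, but it needs many edges that miss the random set altogether.
In the regime that gives Theorem~\ref{thm:lines}, no line of $\cG$ does so, and we use the geometry of the plane instead.
The key step is Lemma~\ref{lemma:sweep}, which implies that, for an arbitrary random subset of $V$, the points of a typical line of $\cG$ belong to it almost independently once everything above the line has been revealed.
Conditioning in order to create near-independence is a familiar device, see~\cite{RT} and, for lower tails in hypergraphs,~\cite{KS}.
The proof of our lemma is an entropy version of Lov\'asz's rotating line argument for halving lines~\cite{Lovasz}; for the matroid form of that problem, see~\cite{Dey,Eppstein}.

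\subsection*{Organisation}

Section~\ref{sec:estimates} collects standard facts about concentration and entropy.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and deduce the lower bounds in Theorems~\ref{thm:lines} and~\ref{thm:hyperplanes} in Section~\ref{sec:lower}.
Section~\ref{sec:weak} treats weak nets.
The upper bounds are proved in Section~\ref{sec:upper}, which can be read on its own.

\subsection*{Statement on the use of AI}

The arguments and the text of this note were produced by Claude, an AI system.

\section{Probabilistic estimates}
\label{sec:estimates}

We use the inequalities of Chebyshev and Chernoff in the following form.

\begin{lemma}
  \label{lemma:concentration}
  If $Z$ is a sum of independent Bernoulli variables and $\mu \coloneqq \Ex[Z]$, then, for all $t > 0$ and $\delta \in (0,1)$,
  \[
    \Pr(|Z-\mu| \ge t) \le \mu/t^2
    \qquad
    \text{and}
    \qquad
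    \Pr\bigl(Z \le (1-\delta)\mu\bigr) \le \exp(-\delta^2\mu/2).
  \]
\end{lemma}

We write $H$, $I$, and $D$ for entropy, mutual information, and relative entropy, and use their basic properties freely, see~\cite{CT}.
Pinsker's inequality implies that, if $X$, $Y$, and $Z$ take finitely many values and the event $\cE$ is determined by $X$, then
\begin{equation}
  \label{eq:pinsker}
  2 \Ex\Bigl[\bigl(\Pr(\cE \mid Y, Z) - \Pr(\cE \mid Z)\bigr)^2\Bigr] \le I(X;Y \mid Z).
\end{equation}
A Bernoulli variable with mean $q$ has entropy at most $q \log(e/q)$, and $\log t \le t-1$ gives
\begin{equation}
  \label{eq:tangent}
  q \log(es/q) \le s \qquad \text{for all $q \ge 0$ and $s > 0$.}
\end{equation}

\begin{lemma}
  \label{lemma:comparison}
  For any probability measures $\sP$ and $\sQ$ on a finite set and any event $\cE$,
  \[
    \sP(\cE) \le 2\sQ(\cE) + 2D(\sP \,\|\, \sQ)
    \qquad
    \text{and}
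    \qquad
    \sQ(\cE) \le 2\sP(\cE) + 2D(\sP \,\|\, \sQ).
  \]
\end{lemma}
\begin{proof}
  By Jensen's inequality, $\Ex_{\sP}[f] - D(\sP \,\|\, \sQ) \le \log \Ex_{\sQ}[e^f] \le \Ex_{\sQ}[e^f-1]$ for every function $f$.
  Take $f = \1_{\cE}$ and $f = -\1_{\cE}$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:main}

We state our three key lemmas for an arbitrary finite set $W \subseteq \mathbb{R}^2$, as Section~\ref{sec:weak} needs this generality.
All lines are non-vertical unless we say otherwise.
The line of slope $\theta$ through a point $v$ is denoted by $\ell(v,\theta)$, and $\theta$ is \emph{critical} if some line of slope $\theta$ contains two points of $W$.

A \emph{labelling} of $W$ is a family $X = (X_v)_{v \in W}$ of random variables, each with finitely many values and with any joint distribution.
For $U \subseteq \mathbb{R}^2$, let $X_U \coloneqq (X_v)_{v \in U \cap W}$.
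For a line $\ell$, let $X_\ell^\uparrow$ consist of the labels of the points strictly above $\ell$.
Sums and products over $v \in \ell$ always range over $\ell \cap W$.
Define
\[
  \tau_X(\ell) \coloneqq \sum_{v \in \ell} H(X_v \mid X_\ell^\uparrow) - H(X_\ell \mid X_\ell^\uparrow),
\]
which is nonnegative and vanishes unless $|\ell \cap W| \ge 2$.
Let $\sQ_\ell^X$ be the distribution of the pair $(X_\ell^\uparrow, X_\ell)$ obtained by sampling $X_\ell^\uparrow$ from its true law and then sampling the labels on $\ell$ \emph{independently}, each from its true conditional law given $X_\ell^\uparrow$.
The relative entropy of the true law of this pair with respect to $\sQ_\ell^X$ is exactly $\tau_X(\ell)$.
By Lemma~\ref{lemma:comparison}, every event $\cE$ determined by $(X_\ell^\uparrow, X_\ell)$ satisfies
\begin{equation}
  \label{eq:comparison}
  \Pr(\cE) \le 2\sQ_\ell^X(\cE) + 2\tau_X(\ell)
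  \qquad
  \text{and}
  \qquad
  \sQ_\ell^X(\cE) \le 2\Pr(\cE) + 2\tau_X(\ell).
\end{equation}
The first lemma bounds the sum of these errors over all lines in the plane.

\begin{lemma}
  \label{lemma:sweep}
  If $W$ is covered by $w+1$ vertical lines, then every labelling $X$ of $W$ satisfies
  \[
    \sum_{\ell} \tau_X(\ell) \le w \cdot H(X).
  \]
\end{lemma}

A random set $\bT \subseteq W$ is \emph{marked} by $X$ if, for each $v \in W$, the event $v \in \bT$ is determined by $X_v$.
The \emph{predictions} for $\bT$ are then the random variables
\[
  q_v(\theta) \coloneqq \Pr\bigl(v \in \bT \mid X_{\ell(v,\theta)}^\uparrow\bigr).
\]
The second lemma says that predictions vary slowly with the slope.

\begin{lemma}
  \label{lemma:stability}
  Let $\bT$ be marked by a labelling $X$ of $W$ and let $J$ be a closed interval that contains at most $t$ critical slopes.
  For all $\theta, \theta' \in J$,
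  \[
    \sum_{v \in W} \Ex\bigl[(q_v(\theta) - q_v(\theta'))^2\bigr] \le 2t \sum_{\ell \text{ with slope in } J} \tau_X(\ell).
  \]
\end{lemma}

The third says that few points of a spread-out set can be predicted.

\begin{lemma}
  \label{lemma:predictable}
  Let $\bT$ be marked by a labelling $X$ of $W$ and let $\Lambda \coloneqq \sum_{v \in W} H(X_v \mid \1_{v \in \bT})$.
  Suppose that $\bT$ is always contained in a fixed set $V \subseteq W$ and that, for some $p > 0$, we have $\Pr(\bT = T) \le e^n p^{|T|}$ for all $T \subseteq V$.
  Then, for every slope $\theta$ and all $K \ge 1$ and $\xi > ep$,
  \[
    \log\left(\frac{\xi}{ep}\right) \cdot \sum_{v \in W} \Ex\bigl[q_v(\theta) \1_{q_v(\theta) > \xi}\bigr] \le n + \Lambda + \Ex|\bT| \cdot \log K + \frac{p|V|}{K}.
  \]
\end{lemma}

We postpone the proofs of the lemmas and derive Theorem~\ref{thm:main}.
The idea is as follows.
If all predictions for $\bS$ were small, then near-independence would force a typical line to contain almost $\log n$ points of $\bS$.
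Some predictions may be large, however, and we can only conclude that a typical line either contains this many points or meets a set $\bF \subseteq \bS$ of $O(n)$ predictable points.
We then discard most of $\bS \setminus \bF$.
What remains carries too little information to predict $\bF$, and a second use of near-independence gives a contradiction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Asymptotic notation refers to $n \to \infty$, with $\eta$ and $\kappa$ fixed.
  Let
  \[
    L \coloneqq \log n,
    \qquad
    p \coloneqq \kappa L/k,
    \qquad
    \lambda \coloneqq (1-7\eta)L,
  \]
  so that $\log(1/p) = (\eta-o(1))L$.
  Suppose for a contradiction that $\Ex|\bS| < (1-9\eta)nL$.
  Then
  \begin{equation}
    \label{eq:S-small}
    \Ex|\bS| \le (1-\eta)\lambda A.
  \end{equation}
  We use the lemmas with $W = V$.
  By Lemma~\ref{lemma:sweep}, every labelling $Y$ of $V$ with at most three possible labels satisfies
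  \begin{equation}
    \label{eq:total}
    \sum_\ell \tau_Y(\ell) \le k |V| \log 3 \le 2k^2 n.
  \end{equation}

  \smallskip
  \noindent
  \emph{Step 1: A window of slopes.}
  Let $X_v \coloneqq \1_{v \in \bS}$ and let $q_v(\theta)$ be the corresponding predictions for $\bS$.
  The real intervals $[(j-1)k^3+1, jk^3]$ with $1 \le j \le \lfloor n/k^5 \rfloor$ are disjoint, so, by~\eqref{eq:total}, one of them, say $J$, satisfies
  \begin{equation}
    \label{eq:window}
    \sum_{\ell \text{ with slope in } J} \tau_X(\ell) \le 4k^7.
  \end{equation}
  Let $\bl$ be chosen uniformly from the $k^3A$ lines of $\cG$ with slope in $J$, independently of everything else.
  We shall often use the following remark: given its slope, $\bl$ is uniformly distributed over $A$ disjoint lines, so it contains any given point with probability at most $1/A$.

  Fix some $b_0 \in J$.
  Critical slopes are fractions with denominator at most $k$, so $J$ contains at most $k^5$ of them.
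  By Lemma~\ref{lemma:stability} and~\eqref{eq:window}, for every $b \in J$,
  \begin{equation}
    \label{eq:slow}
    \sum_{v \in V} \Ex\bigl[(q_v(b) - q_v(b_0))^2\bigr] \le 8k^{12} = o(n).
  \end{equation}
  Define
  \[
    \bF \coloneqq \{v \in \bS : q_v(b_0) > \eta/2\}
  \]
  and $C \coloneqq 2\kappa/\eta$.
  Lemma~\ref{lemma:predictable}, with $\bT = \bS$, $\Lambda = 0$, $K=1$, and $\xi = \eta/2$, gives
  \begin{equation}
    \label{eq:F-small}
    \Ex|\bF| = \sum_{v \in V} \Ex\bigl[q_v(b_0) \1_{q_v(b_0) > \eta/2}\bigr] \le \frac{n + p|V|}{(\eta-o(1))L} \le CA.
  \end{equation}

  \smallskip
  \noindent
  \emph{Step 2: Lines that miss $\bF$ contain many points of $\bS$.}
  We claim that
  \begin{equation}
    \label{eq:dichotomy}
    \Pr\bigl(\bl \cap \bF = \emptyset \text{ and } |\bl \cap \bS| \le \lambda\bigr) = o(1).
  \end{equation}
  For a line $\ell \in \cG$ of slope $b \in J$, let $\cE_\ell$ be the event that $|\ell \cap \bS| \le \lambda$ and that $\bS$ misses the set $U \coloneqq \{v \in \ell \cap V : q_v(b) > \eta\}$.
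  This event is determined by $(X_\ell^\uparrow, X_\ell)$.
  To bound $\sQ_\ell^X(\cE_\ell)$, condition on $X_\ell^\uparrow$, which determines $U$ and $\sigma \coloneqq \sum_{v \in \ell \setminus U} q_v(b)$.
  If $\sigma \ge (1-6\eta)L$, then $\sigma - \lambda \ge \eta\sigma$, and Lemma~\ref{lemma:concentration} shows that the conditional $\sQ_\ell^X$-probability of $\cE_\ell$ is at most $1/(\eta^2\sigma) = O(1/L)$.
  If $\sigma < (1-6\eta)L$, then, since $1-q \ge e^{-(1+\eta)q}$ for $q \in [0,\eta]$, this probability is at most
  \[
    \prod_{v \in U} \bigl(1-q_v(b)\bigr) \le e^{(1+\eta)\sigma} \prod_{v \in \ell} \bigl(1-q_v(b)\bigr) \le n^{1-5\eta} \cdot \sQ_\ell^X\bigl(\ell \cap \bS = \emptyset \mid X_\ell^\uparrow\bigr).
  \]
  As $\bS$ is a transversal, \eqref{eq:comparison} gives $\sQ_\ell^X(\ell \cap \bS = \emptyset) \le 2\tau_X(\ell)$.
  Averaging over $X_\ell^\uparrow$ and using~\eqref{eq:comparison} again, we obtain
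  \[
    \Pr(\cE_\ell) \le 2\sQ_\ell^X(\cE_\ell) + 2\tau_X(\ell) \le O(1/L) + 6n^{1-5\eta} \cdot \tau_X(\ell).
  \]
  By~\eqref{eq:window}, we have $\Ex[\tau_X(\bl)] \le 4k^4/A = O(n^{4\eta-1})$, and so $\Pr(\cE_\bl) = o(1)$.

  If the event in~\eqref{eq:dichotomy} holds and $\cE_\bl$ does not, then some $v \in \bl \cap \bS$ has $q_v(b) > \eta$ and $q_v(b_0) \le \eta/2$, where $b$ is the slope of $\bl$.
  By~\eqref{eq:slow} and Markov's inequality, this has probability at most $(4/\eta^2) \cdot o(n)/A = o(1)$.
  This proves~\eqref{eq:dichotomy}.

  \smallskip
  \noindent
  \emph{Step 3: Thinning.}
  Let $m \coloneqq \sqrt{L}$ and form $\bS'$ by keeping each point of $\bS \setminus \bF$ independently with probability $m/\lambda$.
  Let $\cE_\ell'$ be the event that
  \[
    \ell \cap \bF = \emptyset
    \qquad
    \text{and}
    \qquad
    |\ell \cap \bS'| \le (1-\eta/4)m.
  \]
  Given an outcome of $\bS$ with $\ell \cap \bF = \emptyset$ and $|\ell \cap \bS| > \lambda$, the variable $|\ell \cap \bS'|$ is binomial with mean greater than $m$, so $\cE_\ell'$ has conditional probability at most $16/(\eta^2m)$.
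  Together with~\eqref{eq:dichotomy}, this gives $\Pr(\cE_\bl') = o(1)$.

  Let $Y_v$ record whether $v$ lies in $\bF$, in $\bS'$, or in neither.
  The labelling $Y$ is independent of $\bl$, and~\eqref{eq:total} gives $\Ex[\tau_Y(\bl)] \le 2k^2n/(k^3A) = o(1)$.
  Hence, by~\eqref{eq:comparison},
  \begin{equation}
    \label{eq:Q-small}
    \Ex\bigl[\sQ_\bl^Y(\cE_\bl')\bigr] = o(1).
  \end{equation}

  \smallskip
  \noindent
  \emph{Step 4: The contradiction.}
  The set $\bT \coloneqq \bF \cup \bS'$ is marked by $Y$, and it satisfies $\Pr(\bT = T) \le \Pr(T \subseteq \bS) \le e^np^{|T|}$.
  By~\eqref{eq:S-small} and~\eqref{eq:F-small}, we have $\Ex|\bT| \le (C+m)n$.
  Apply Lemma~\ref{lemma:predictable} to $Y$ and $\bT$, with $K = L$ and $\xi = 1/2$.
  Here $\Lambda \le \Ex|\bT| \cdot \log 2$, so the right-hand side in the lemma is at most
  \[
    n + (C+m) \, n \log(2L) + 2\kappa n = o(nL).
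  \]
  Consequently, for each slope, the expected number of points whose prediction for $\bT$ exceeds $1/2$ is $o(n)$, uniformly in the slope.

  Given that $\bl = \ell$, put $f_v \coloneqq \Pr(v \in \bF \mid Y_\ell^\uparrow)$ and $g_v \coloneqq \Pr(v \in \bS' \mid Y_\ell^\uparrow)$ for $v \in \ell \cap V$.
  We have just seen that, with probability $1-o(1)$, all the $f_v$ are at most $1/2$.
  Moreover, \eqref{eq:F-small} and~\eqref{eq:S-small} give
  \[
    \Ex \sum_{v \in \bl} f_v = \Ex|\bl \cap \bF| \le C
    \qquad
    \text{and}
    \qquad
    \Ex \sum_{v \in \bl} g_v = \Ex|\bl \cap \bS'| \le (1-\eta)m.
  \]
  Since $(1-\eta)/(1-\eta/2) \le 1-\eta/2$, Markov's inequality shows that the conditions
  \[
    \sum_{v \in \bl} g_v \le (1-\eta/2)m,
    \qquad
    \sum_{v \in \bl} f_v \le 4C/\eta,
    \qquad
    \max_{v \in \bl \cap V} f_v \le 1/2
  \]
  hold simultaneously with probability at least $\eta/2 - \eta/4 - o(1) \ge \eta/5$.
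  Condition on an outcome of $\bl$ and $Y_\bl^\uparrow$ for which they hold.
  Under $\sQ_\bl^Y$, the line then misses $\bF$ with probability $\prod_{v \in \bl}(1-f_v) \ge e^{-8C/\eta}$.
  By Lemma~\ref{lemma:concentration}, it contains more than $(1-\eta/4)m$ points of $\bS'$ with probability at most $16/(\eta^2m)$.
  Therefore
  \[
    \Ex\bigl[\sQ_\bl^Y(\cE_\bl')\bigr] \ge \frac{\eta}{5} \cdot \bigl(e^{-8C/\eta} - o(1)\bigr),
  \]
  which contradicts~\eqref{eq:Q-small}.
\end{proof}

In the next two proofs, $\theta^+$ and $\theta^-$ denote slopes slightly larger and slightly smaller than a critical slope $\theta$.
If $\ell$ has slope $\theta$ and $v \in \ell \cap W$, then the points of $W$ above $\ell(v,\theta^+)$ are those above $\ell$ together with those on $\ell$ to the left of $v$.
The same holds for $\theta^-$, with `right' in place of `left'.
Further, if $v_1, \dotsc, v_s$ are the points of $\ell \cap W$ in any order, then the chain rule gives
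\begin{equation}
  \label{eq:chain}
  \tau_X(\ell) = \sum_{i=2}^s I\bigl(X_{v_i} ; X_{v_1}, \dotsc, X_{v_{i-1}} \mid X_\ell^\uparrow\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemma:sweep}]
  Each of the $w$ gaps between consecutive vertical lines splits $W$ into a left part $W_1$ and a right part $W_2$.
  Fix one such split and, for non-critical $\theta$, let
  \[
    \Phi(\theta) \coloneqq \sum_{v \in W_1} H\bigl(X_v \mid X_{\ell(v,\theta)}^\uparrow\bigr).
  \]
  If we list the points $(x,y)$ of $W$ in decreasing order of $y - \theta x$, then the predecessors of $v$ are exactly the points above $\ell(v,\theta)$.
  The same sum taken over all of $W$ thus equals $H(X)$, and so $0 \le \Phi(\theta) \le H(X)$.

  The function $\Phi$ is constant between consecutive critical slopes.
  If $\theta$ is critical, then the chain rule, applied along each line of slope $\theta$, yields
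  \[
    \Phi(\theta^+) = \sum_{\ell} H\bigl(X_{\ell \cap W_1} \mid X_\ell^\uparrow\bigr)
    \qquad
    \text{and}
    \qquad
    \Phi(\theta^-) = \sum_{\ell} H\bigl(X_{\ell \cap W_1} \mid X_\ell^\uparrow, X_{\ell \cap W_2}\bigr),
  \]
  where both sums range over these lines.
  Hence the jump of $\Phi$ at $\theta$ is the sum of $I(X_{\ell \cap W_1} ; X_{\ell \cap W_2} \mid X_\ell^\uparrow)$ over the lines of slope $\theta$.
  Adding up all jumps, we get
  \begin{equation}
    \label{eq:one-cut}
    \sum_{\ell} I\bigl(X_{\ell \cap W_1} ; X_{\ell \cap W_2} \mid X_\ell^\uparrow\bigr) \le H(X),
  \end{equation}
  where the sum now ranges over all lines.

  Finally, use~\eqref{eq:chain} with the points of each line listed from left to right.
  The $i$th term is at most $I(X_{\ell \cap W_1} ; X_{\ell \cap W_2} \mid X_\ell^\uparrow)$ for the split immediately to the left of $v_i$, and different indices $i$ give different splits.
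  Summing~\eqref{eq:one-cut} over the $w$ splits completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:stability}]
  Write $q(\theta) \coloneqq (q_v(\theta))_{v \in W}$ and consider the norm $\|z\| \coloneqq (\sum_v \Ex[z_v^2])^{1/2}$ on random vectors.
  The map $\theta \mapsto q(\theta)$ is constant on every interval free of critical slopes.
  For a critical slope $\theta$, let $\tau_\theta$ be the sum of $\tau_X(\ell)$ over all lines of slope $\theta$.
  Apply~\eqref{eq:pinsker} to each term of~\eqref{eq:chain}, first with the points of each such line listed from left to right and then from right to left.
  This shows that both $\|q(\theta^+) - q(\theta)\|^2$ and $\|q(\theta^-) - q(\theta)\|^2$ are at most $\tau_\theta/2$.
  By the triangle and Cauchy--Schwarz inequalities, any two values of $q$ on $J$ are at distance at most
  \[
    \sum_\theta 2\sqrt{\tau_\theta/2} \le \Bigl(2t \sum_\theta \tau_\theta\Bigr)^{1/2},
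  \]
  where $\theta$ ranges over the critical slopes in $J$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:predictable}]
  Write $q_v \coloneqq q_v(\theta)$ and note that $q_v = 0$ for $v \notin V$ and that $\sum_v \Ex[q_v] = \Ex|\bT|$.
  The assumption on $\bT$ gives
  \[
    H(X) \ge H(\bT) \ge \Ex|\bT| \cdot \log(1/p) - n.
  \]
  On the other hand, list $W$ in decreasing order of $y-\theta x$, breaking ties arbitrarily.
  Since conditioning does not increase entropy, the chain rule gives
  \[
    H(X) \le \sum_{v \in W} H\bigl(X_v \mid X_{\ell(v,\theta)}^\uparrow\bigr) \le \Lambda + \sum_{v \in W} H\bigl(\1_{v \in \bT} \mid X_{\ell(v,\theta)}^\uparrow\bigr) \le \Lambda + \sum_{v \in V} \Ex\bigl[q_v \log(e/q_v)\bigr].
  \]
  Comparing the two bounds, we find that
  \[
    \sum_{v \in V} \Ex\left[q_v \log\frac{q_v}{ep}\right] \le n + \Lambda.
  \]
  To finish, observe that every $q \ge 0$ satisfies
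  \[
    q \log\frac{q}{ep} \ge q \1_{q > \xi} \cdot \log\frac{\xi}{ep} - q \log K - \frac{p}{K}.
  \]
  This is clear when $q > \xi$, and otherwise it is~\eqref{eq:tangent} with $s = p/K$.
\end{proof}

\section{Lower bounds for epsilon nets for lines and hyperplanes}
\label{sec:lower}

Fix $\eta \in (0,1/20]$, keep the notation of~\eqref{eq:grid}, and let $L \coloneqq \log n$ and $r \coloneqq 6L/\eta^2$.

\begin{lemma}
  \label{lemma:planar-set}
  For all sufficiently large $n$, there is a set $R \subseteq \br{k} \times \br{n}$ such that
  \begin{enumerate}
  \item[(a)] $|R| \le (1+\eta)rn$;
  \item[(b)] every line of $\cG$ contains at least $(1-\eta)r$ points of $R$;
  \item[(c)] every transversal $S$ of $\cG$ with $|S \setminus R| \le n/L$ has at least $(1-9\eta)nL$ points.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\bR$ contain each point of $\br{k} \times \br{n}$ independently with probability $p \coloneqq r/k$.
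  By Lemma~\ref{lemma:concentration}, (a) fails with probability $o(1)$, and (b) fails with probability at most $|\cG| \cdot n^{-3} = o(1)$.
  It thus suffices to show that (c) fails with probability less than $1/2$.

  Suppose otherwise.
  Condition on the failure of (c) and let $\bS$ be a transversal that witnesses it, chosen by some fixed rule.
  If $T \subseteq \bS$, then some subset of $T$ of size at least $|T|-n/L$ lies in $\bR$.
  Conditioning at most doubles the probability of this event, so
  \[
    \Pr(T \subseteq \bS) \le 2 \cdot 2^{|T|} p^{|T|-n/L} \le e^n (2p)^{|T|},
  \]
  where we used that $1/p \le \sqrt{n}$.
  Theorem~\ref{thm:main}, with $\kappa = 12/\eta^2$, gives $\Ex|\bS| \ge (1-9\eta)nL$.
  But $|\bS|$ is always smaller than this, a contradiction.
\end{proof}

We now show that, for every fixed $d \ge 2$ and all sufficiently small $\eps$,
\begin{equation}
  \label{eq:lower}
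  h_d(\eps) \ge (1-12\eta) \cdot \frac{d-1}{\eps} \log\frac{1}{\eps}.
\end{equation}
As $\eta$ is arbitrary, this proves the lower bounds in Theorems~\ref{thm:lines} and~\ref{thm:hyperplanes}.

For $d=2$, let $n \coloneqq \lfloor (1-2\eta)/\eps \rfloor$ and take the set $R$ from Lemma~\ref{lemma:planar-set}.
By (a), we have $\eps|R| \le (1-\eta)r$.
By (b), every $\eps$-net of $R$ for lines is therefore a transversal of $\cG$, and (c) gives~\eqref{eq:lower}.

For $d \ge 3$, we place copies of $R$ on many planes that share the line $x=0$, like the pages of a book.
Let
\[
  M \coloneqq \bigl\lceil \log^2(1/\eps) \bigr\rceil
  \qquad
  \text{and}
  \qquad
  n \coloneqq \left\lfloor \frac{(1-2\eta)(d-1)}{\eps M} \right\rfloor,
\]
so that $L = (1-o(1))\log(1/\eps)$, and take $R$ from Lemma~\ref{lemma:planar-set}.
Choose $u_1, \dotsc, u_M \in \mathbb{R}^{d-1}$ whose coordinates are algebraically independent over the rationals.
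Define $\phi_i \colon \mathbb{R}^2 \to \mathbb{R}^d$ by $\phi_i(x,y) \coloneqq (xu_i, y)$ and let
\[
  P \coloneqq \phi_1(R) \cup \dotsb \cup \phi_M(R).
\]
The union is disjoint, because no two of the $u_i$ are parallel and $R$ misses the line $x=0$.
By (a), we have $\eps|P| \le (d-1)(1-\eta)r$.

\begin{lemma}
  \label{lemma:book}
  If $i_1, \dotsc, i_{d-1} \in \br{M}$ are distinct and $\ell_1, \dotsc, \ell_{d-1} \in \cG$ all pass through a point $(0,a)$, then some hyperplane meets $P$ in precisely $\bigcup_j \phi_{i_j}(\ell_j \cap R)$.
\end{lemma}
\begin{proof}
  Let $b_j \ge 1$ be the slope of $\ell_j$.
  The vectors $u_{i_j}$ form a basis of $\mathbb{R}^{d-1}$, so there is a unique vector $\beta$ with $\langle \beta, u_{i_j} \rangle = b_j$ for all $j$.
  It is nonzero, and its coordinates lie in the field generated by those of the $u_{i_j}$.
  Hence $\langle \beta, u_i \rangle$ is irrational for every other index $i$.
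  The preimage under $\phi_i$ of the hyperplane $\{(z,y) : y = a + \langle \beta, z \rangle\}$ is the line $y = a + \langle \beta, u_i \rangle x$.
  For $i = i_j$, this line is $\ell_j$.
  For every other $i$, its only integer point is $(0,a)$, which is not in $R$.
\end{proof}

Let $S$ be an $\eps$-net of $P$ for hyperplanes.
Put $S_i \coloneqq \{v \in R : \phi_i(v) \in S\}$ and let $Z_i$ be the set of points $(0,a)$ that lie on a line of $\cG$ disjoint from $S_i$.
Then $S_i \cup Z_i$ is a transversal of $\cG$.
No point lies in $d-1$ of the sets $Z_i$, since otherwise Lemma~\ref{lemma:book} and (b) would give a hyperplane that misses $S$ and contains at least $(d-1)(1-\eta)r \ge \eps|P|$ points of $P$.
Thus $\sum_i |Z_i| \le dn$, and all but at most $dL$ indices $i$ satisfy $|Z_i| \le n/L$.
Applying (c) to $S_i \cup Z_i$ for each of these indices, we obtain
\[
  |S| \ge (M-dL) \cdot \bigl((1-9\eta)nL - n/L\bigr) = \bigl(1-9\eta-o(1)\bigr) \cdot MnL,
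\]
and~\eqref{eq:lower} follows from the choice of $n$.

\section{Lower bound for weak epsilon nets for lines}
\label{sec:weak}

We use the notation of~\eqref{eq:grid} with $\eta \coloneqq 1/20$.
Let $L \coloneqq \log n$ as before, but now put $r \coloneqq \lfloor L/(25\log L) \rfloor$.

\begin{lemma}
  \label{lemma:weak}
  For all sufficiently large $n$, there is a set $R \subseteq \br{k} \times \br{n}$ with $|R| \le 2n$ such that the lines of $\cG$ containing at least $r$ points of $R$ cannot be pierced by $n/1000$ or fewer points of $\mathbb{R}^2$.
\end{lemma}

To deduce Theorem~\ref{thm:weak}, take $n \coloneqq \bigl\lfloor \log(1/\eps)/(60\eps\log\log(1/\eps)) \bigr\rfloor$ and $P \coloneqq R$.
For small $\eps$, we have $\eps|P| \le 2\eps n \le r$, so every weak $\eps$-net has more than $n/1000$ points.

\begin{proof}[Proof of Lemma~\ref{lemma:weak}]
  Let $W$ consist of $V$ and all points of the plane that lie on more than $B/k+1$ lines of $\cG$.
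  Among the lines of $\cG$ through a point $(x,y)$ of the latter kind, some two have slopes that differ by at most $k$, and some two have slopes that differ by at least $B/k$.
  It follows that $x$ is a fraction with denominator at most $k$ and that $|x| \le nk/B \le 2k^3$.
  Hence $W$ is covered by $5k^5$ vertical lines.
  Moreover, $|W| \le |V| + |\cG|^2 \le n^4$.

  Let $c \coloneqq 1/1000$ and suppose that the lemma fails.
  Let $\bR$ contain each point of $\br{k} \times \br{n}$ independently with probability $p \coloneqq 1/k$.
  If $|\bR| \le 2n$, choose, by a fixed rule, a piercing set of size at most $cn$ as in the statement, and let $\bS$ be its intersection with $W$.
  Otherwise, let $\bS \coloneqq \emptyset$.
  Let $\bl$ be an independent, uniformly random line of $\cG$ and let $\cE_\ell$ be the event that $|\ell \cap \bR| \ge r$ and $\ell \cap \bS = \emptyset$.
  When $\cE_\bl$ holds, either $|\bR| > 2n$ or $\bl$ contains a point of the piercing set outside $W$.
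  Thus
  \[
    \Pr(\cE_\bl) \le \frac{1}{n} + \frac{cn(B/k+1)}{AB} \le \frac{1}{k}.
  \]
  Label $W$ by $X_v \coloneqq (\1_{v \in \bR}, \1_{v \in \bS})$.
  Since $X$ is a function of $\bR$, we have $H(X) \le kn$, and Lemma~\ref{lemma:sweep} gives $\Ex[\tau_X(\bl)] \le 5k^6n/(AB) = O(k^8/n) \le 1/k$.
  By~\eqref{eq:comparison},
  \begin{equation}
    \label{eq:weak-upper}
    \Ex\bigl[\sQ_\bl^X(\cE_\bl)\bigr] \le 4/k \le 4n^{-1/20}.
  \end{equation}

  We now bound this expectation from below.
  Given that $\bl = \ell$, let $q_v$, $f_v$, and $g_v$, for $v \in \ell \cap W$, be the conditional probabilities given $X_\ell^\uparrow$ that $v$ lies in $\bR$, in $\bS$, and in $\bR \setminus \bS$, respectively.
  Apply Lemma~\ref{lemma:predictable} with $\bT = \bR$, $K=1$, and $\xi \coloneqq e/\sqrt{k}$, so that $\log(\xi/(ep)) \ge L/40$.
  By~\eqref{eq:tangent} with $s = 1/|W|$,
  \[
    \Lambda \le \sum_{v \in W} H(\1_{v \in \bS}) \le \Ex|\bS| \cdot \log|W| + 1 \le 4cnL + 1.
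  \]
  Conditioning on the slope of $\bl$, we conclude that
  \[
    \Ex \sum_{v \in \bl} q_v \1_{q_v > \xi} \le \frac{40}{L} \cdot \frac{4cnL + O(n)}{A} \le \frac12.
  \]
  Let $\sigma \coloneqq \sum_{v \in \bl} q_v \1_{q_v \le \xi}$.
  As $|\bl \cap \bR| \sim \Bin(k,1/k)$, we have $\Ex[\sigma] \ge 1/2$ and, by Jensen's inequality, $\Ex[\sigma^2] \le \Ex\bigl[|\bl \cap \bR|^2\bigr] \le 2$.
  The Paley--Zygmund inequality gives $\Pr(\sigma \ge 1/4) \ge 1/32$, while Markov's inequality gives $\Pr\bigl(\sum_{v \in \bl} f_v > 1/8\bigr) \le 8cn/A \le 1/64$.
  So, with probability at least $1/64$,
  \[
    \sigma \ge 1/4
    \qquad
    \text{and}
    \qquad
    \sum_{v \in \bl} f_v \le 1/8.
  \]

  Condition on such an outcome of $\bl$ and $X_\bl^\uparrow$.
  Since $q_v - f_v \le g_v \le q_v$, those $g_v$ that do not exceed $\xi$ add up to at least $1/8$.
  As $\xi \le 1/(16r)$, we can greedily choose $r$ disjoint subsets of $\bl \cap W$ on each of which the sum of the $g_v$ lies between $1/(16r)$ and $1/(8r)$.
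  Under $\sQ_\bl^X$, the line misses $\bS$ with probability at least $7/8$.
  Given this, its points belong to $\bR$ independently, with probabilities $g_v/(1-f_v) \ge g_v$.
  Each of the $r$ subsets then meets $\bR$ with probability at least $1 - e^{-1/(16r)} \ge 1/(32r) \ge 1/L$, independently of the others.
  Therefore
  \[
    \Ex\bigl[\sQ_\bl^X(\cE_\bl)\bigr] \ge \frac{1}{64} \cdot \frac78 \cdot L^{-r} \ge \frac{n^{-1/25}}{100},
  \]
  which contradicts~\eqref{eq:weak-upper} for large $n$.
\end{proof}

\section{Upper bound for bounded VC-dimension}
\label{sec:upper}

To complete the proofs of Theorems~\ref{thm:lines} and~\ref{thm:hyperplanes}, we show that $f_d(\eps) \le (d-1+o(1))/\eps \cdot \log(1/\eps)$ for every fixed $d \ge 2$.
We take a random sample that is too small to be a net and then repair it.
This strategy goes back to Chazelle and Friedman~\cite{CF}, and Mustafa, Dutta, and Ghosh~\cite{MDG} combined it with packings, as we do here.

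Let $\cH$ be a hypergraph of VC-dimension at most $d$ on an arbitrary finite set $V$.
We need three known facts.
First, by Haussler's packing theorem~\cite{Haussler}, a family of edges whose pairwise symmetric differences have size at least $\delta|V|$, where $0 < \delta \le 1$, has $O_d(\delta^{-d})$ members.
Second, by the Sauer--Shelah lemma~\cite{Sauer}, the edges have at most $(N+1)^d$ distinct intersections with any set of at most $N$ vertices.
Third, $f_d(1/2)$ is finite~\cite{HW}.

Fix an integer $m > 3 \cdot 2^d$ and let $\gamma \coloneqq 3 \cdot 2^d/m$.
For a nonempty set $C \subseteq V$, let
\[
  \cH_C \coloneqq \{E \in \cH : |C \setminus E| \le |C|/m\}.
\]
The next lemma follows from the double sampling argument of~\cite{VC,HW,KPW}.

\begin{lemma}
  \label{lemma:cluster}
  For every $j \ge 0$, the probability $\pi_j$ that $j$ independent, uniformly random points of $C$ all avoid some one edge of $\cH_C$ is at most $2m^d\gamma^j$.
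\end{lemma}
\begin{proof}
  We may assume that $j \ge 1$.
  Draw $x_1, \dotsc, x_{mj}$ from $C$ uniformly and independently, and let $D_E \coloneqq \{i \in \br{mj} : x_i \notin E\}$ for $E \in \cH$.
  Suppose that $x_1, \dotsc, x_j$ avoid an edge of $\cH_C$ and fix one such edge $E$.
  The expected number of further indices in $D_E$ is at most $j$, so there are at most $2j$ of them with probability at least $1/2$.
  Hence, with probability at least $\pi_j/2$, some set $D_E$ of size at most $3j$ contains $\br{j}$.

  By symmetry, the probability of this event does not change if we replace $\br{j}$ by an independent, uniformly random $j$-element subset of $\br{mj}$.
  For each outcome of the sequence, there are at most $(mj+1)^d \le m^d2^{dj}$ distinct sets $D_E$.
  Thus
  \[
    \frac{\pi_j}{2} \le m^d 2^{dj} \cdot \binom{3j}{j} \Big/ \binom{mj}{j} \le m^d 2^{dj} (3/m)^j = m^d\gamma^j. \qedhere
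  \]
\end{proof}

Call an edge \emph{heavy} if it has at least $\eps|V|$ vertices, and let $\cC$ be a maximal family of heavy edges whose pairwise symmetric differences have size at least $\eps|V|/m$.
Then $|\cC| = O_{d,m}(\eps^{-d})$ and, by maximality, each heavy edge belongs to $\cH_C$ for some $C \in \cC$.
Draw independent, uniformly random points of $V$, their number being Poisson with mean
\[
  t \coloneqq \frac{d-1}{1-\gamma} \cdot \frac{1}{\eps} \log\frac{1}{\eps}.
\]
Say that $C \in \cC$ \emph{fails} if this sample avoids some edge of $\cH_C$.
The number $N_C$ of draws that land in $C$ is Poisson with mean at least $\eps t$ and, given $N_C$, these draws are independent and uniform in $C$.
By Lemma~\ref{lemma:cluster}, the probability that $C$ fails is at most
\[
  2m^d \cdot \Ex\bigl[\gamma^{N_C}\bigr] \le 2m^d e^{-(1-\gamma)\eps t} = 2m^d\eps^{d-1}.
\]
For each $C$ that fails, add to the sample a $1/2$-net of size at most $f_d(1/2)$ for the hypergraph $\{E \cap C : E \in \cH\}$ on $C$; it meets every edge of $\cH_C$.
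The resulting set is an $\eps$-net for $\cH$, and its expected size is at most
\[
  t + |\cC| \cdot 2m^d\eps^{d-1} \cdot f_d(1/2) = t + O_{d,m}(1/\eps).
\]
Since $\gamma \to 0$ as $m \to \infty$, the upper bound follows.

\end{document}
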